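\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lmm}[thrm]{Lemma}
\newtheorem{prpstn}[thrm]{Proposition}
\newtheorem*{cnjctr}{Conjecture}
\numberwithin{equation}{section}

\renewcommand{\phi}{\varphi}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bh}{\mathbf{h}}

\begin{document}
\title{The parity of sifted integers in very short intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Liouville function, restricted to integers with no prime factor below a small power of $x$, has cancellation in most intervals whose length is a power of $\log x$. Earlier unconditional methods for such intervals need a prime factor smaller than the length of the interval. As applications, for most admissible $k$-tuples of polylogarithmic diameter, each of the $2^k$ parity patterns occurs with nearly the expected frequency among the sifted translates, and a similar statement holds for sifted shifts of any set of primes.
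\end{abstract}
\maketitle

\section{Introduction}
A tuple $\bh=(h_1,\dots,h_k)$ of distinct integers is \emph{admissible} if it misses a residue class modulo every prime. Sieve methods count, with good accuracy, the $n\le x$ for which no $n+h_i$ has a prime factor below $x^\rho$, provided $\rho$ is small. Maynard \cite{Dense} showed that for many of these $n$ there are $\gg\log k$ primes among the $n+h_i$. One expects that all $k$ of them are often prime.

The basic obstacle is Selberg's parity phenomenon (see \cite[Section 8]{Polymath}). The information that a sieve uses does not determine whether a sifted integer has an even or an odd number of prime factors. In terms of the Liouville function $\lambda$, the missing statement is the following sifted form of Chowla's conjecture.

\begin{cnjctr}
Fix an admissible tuple $\bh$. Among the $n\le x$ for which no $n+h_i$ has a prime factor below $x^\rho$, each value of $(\lambda(n+h_1),\dots,\lambda(n+h_k))$ occurs with proportion tending to $2^{-k}$ as $x\to\infty$ and then $\rho\to0$.
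\end{cnjctr}

Without the sifting, much is known. Matom\"aki and Radziwi\l\l\ \cite{MR} proved that $\lambda$ cancels in almost all intervals of length $H$ whenever $H\to\infty$, and with Tao \cite{MRT} they proved Chowla's conjecture for almost all tuples in $[1,H]^k$. These arguments begin by extracting a prime factor smaller than $H$, and they discard the integers that have none. When $H<x^\rho$, this discards every integer in the conjecture above.

In this paper we replace the small prime factor by many large ones. This allows us to prove the conjecture for most tuples whose diameter is a power of $\log x$.

\section{Sifted sets}
For $z\ge2$ let $\mathcal S(z)$ be the set of positive integers with no prime factor $p\le z$, and put
\[
V(z)=\prod_{p\le z}\Bigl(1-\frac1p\Bigr),\qquad \nu_z=\frac{\mathbf 1_{\mathcal S(z)}}{V(z)},\qquad \lambda_z=\lambda\nu_z .
\]
Thus $|\lambda_z|=\nu_z\ll\log z$, and $\nu_z$ has mean value $1$. Our information on $\mathcal S(z)$ comes from the fundamental lemma of the sieve \cite[Lemma 6.3]{IK}.

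\begin{lmm}\label{lmm:Fundamental}
Let $r\ge1$ and $2\le z\le D$. There are real numbers $\theta_d^\pm$ with $|\theta_d^\pm|\le1$, supported on squarefree $d\le D$ composed of primes $p\le z$, such that
\[
\sum_{d\mid n}\theta_d^-\le\mathbf 1_{\mathcal S(z)}(n)\le\sum_{d\mid n}\theta_d^+ ,
\]
and such that for every multiplicative $\omega$ with $0\le\omega(p)\le\min(r,p-1)$ we have
\[
\sum_d\theta_d^\pm\frac{\omega(d)}d=\bigl(1+O_r(e^{-\log D/\log z})\bigr)\prod_{p\le z}\Bigl(1-\frac{\omega(p)}p\Bigr).
\]
\end{lmm}

We always take $D=x^{1/4}$. If we remove $\omega(p)\le r$ residue classes modulo each $p\le z$, where $z\le x^\rho$ and $\rho\le1/4$, then the proportion of the integers in $[x,2x)$ that remain is
\begin{equation}\label{eq:Sieve}
\bigl(1+O_r(e^{-1/(4\rho)})\bigr)\prod_{p\le z}\Bigl(1-\frac{\omega(p)}p\Bigr)+O_r(x^{-1/2}).
\end{equation}
(This is trivially true if $\omega(p)=p$ for some $p$.)

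For a tuple $\bb=(b_1,\dots,b_r)$ of distinct integers occupying $\omega_\bb(p)$ classes modulo $p$, define
\[
\beta_p(\bb)=\Bigl(1-\frac{\omega_\bb(p)}p\Bigr)\Bigl(1-\frac1p\Bigr)^{-r},\quad
\mathfrak S(\bb)=\prod_p\beta_p(\bb),\quad \Delta=\prod_{i<j}|b_i-b_j|.
\]
We have $\beta_p=1+O_r(1/p)$ for all $p$, and $\beta_p=1+O_r(1/p^2)$ for $p\nmid\Delta$. By \eqref{eq:Sieve},
\begin{equation}\label{eq:Upper}
\frac1x\sum_{x\le n<2x}\prod_{i=1}^r\nu_z(n+b_i)\ll_r\Bigl(\frac{\Delta}{\phi(\Delta)}\Bigr)^r\qquad(z\le x^{1/4},\ |b_i|<x).
\end{equation}
Every fixed power of $\Delta/\phi(\Delta)$ is bounded on average over the families of tuples that we use. This follows from H\"older's inequality and the classical bound $\sum_{n\le Y}(n/\phi(n))^s\ll_sY$, applied to each difference $b_i-b_j$.

\section{Main results}
\begin{thrm}\label{thrm:Short}
Let $0<\epsilon<1/2$. There are constants $C\ll\log(1/\epsilon)$ and $\rho>0$, depending only on $\epsilon$, such that the following holds for all large $x$. If
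\[
(\log x)^C\le z\le x^\rho,\qquad(\log x)^C\le H\le x,
\]
then for every real $\alpha$ we have
\[
\frac1x\int_x^{2x}\Biggl|\frac1{HV(z)}\sum_{\substack{y<n\le y+H\\ n\in\mathcal S(z)}}\lambda(n)e(\alpha n)\Biggr|^2dy\le\epsilon .
\]
\end{thrm}

The case of most interest is $z=x^\rho$ and $H=(\log x)^C$. Then each integer in the sum has a bounded number of prime factors, and all of them are far larger than $H$. The method of \cite{MR,MRnote} applies to $\lambda_z$ only when $H>z$ (see \cite{Menon} for sharper error terms in the unsifted problem). Its extension to sparse multiplicative functions \cite{MR2} assumes that the function is supported on a positive proportion of the small primes.

It has long been known that $\mathcal S(x^\rho)$ itself is well distributed in most very short intervals \cite{Friedlander}, and Matom\"aki \cite{Matomaki} found integers with at most two prime factors in such intervals. These results do not distinguish parity. Products of exactly two primes are known to lie in almost all intervals of polylogarithmic length \cite{Teravainen,MT}, but there one of the two primes is at most a power of $\log x$.

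We have not reached the primes, which were the natural goal. If we could take $z=2x^{1/2}$ in Theorem \ref{thrm:Short}, we would obtain the prime number theorem in most intervals of polylogarithmic length. Selberg \cite{Selberg} proved this on the Riemann hypothesis, and Guth and Maynard \cite{GM} proved it unconditionally for lengths $x^{2/15+\epsilon}$. Our proof needs $\rho$ to be small in terms of $\epsilon$, for a reason explained in Section \ref{sec:Outline}. In particular we do not increase the number of primes in the clusters of \cite{Dense}.

Theorem \ref{thrm:Short} has the following consequences.

\begin{thrm}\label{thrm:Chowla}
Let $k\ge2$ and $\epsilon>0$. There are $C,\rho>0$, depending only on $k$ and $\epsilon$, such that the following holds for all large $x$. Let $(\log x)^C\le z\le x^\rho$, and let $H$ be an integer with $(\log x)^C\le H\le x^{1/2}$. For $2\le i\le k$ let $g_i$ be any function with $|g_i|\le\nu_{z_i}$, where $2\le z_i\le x^{1/4}$. Then
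\[
\frac1{H^k}\sum_{1\le h_1,\dots,h_k\le H}\Biggl|\frac1x\sum_{x\le n<2x}\lambda_z(n+h_1)\prod_{i=2}^kg_i(n+h_i)\Biggr|\le\epsilon .
\]
\end{thrm}

With $\lambda$ in place of $\lambda_z$ and bounded $g_i$, this is the theorem of \cite{MRT}. Lichtman and Ter\"av\"ainen \cite{LT} allowed the $g_i$ to be supported on the primes, but the factor that supplies the cancellation is unsifted in their work too.

\begin{thrm}\label{thrm:Tuples}
Let $k\ge2$ and $\epsilon>0$. There are $C,\rho>0$, depending only on $k$ and $\epsilon$, such that the following holds for all large $x$. Let $(\log x)^C\le z\le x^\rho$, and let $H$ be an integer with $(\log x)^C\le H\le x^{1/2}$. For all but a proportion $\epsilon$ of the admissible $\bh\in[1,H]^k$, and for all signs $\sigma_1,\dots,\sigma_k\in\{\pm1\}$, the number
\[
\#\{x\le n<2x:\ n+h_i\in\mathcal S(z)\text{ and }\lambda(n+h_i)=\sigma_i\text{ for }1\le i\le k\}
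\]
lies within a factor $1\pm\epsilon$ of $2^{-k}\mathfrak S(\bh)V(z)^kx$.
\end{thrm}

This is the averaged form of the conjecture in the introduction. For $z=x^\rho$ the count has order $x/(\log x)^k$, which is the order predicted for prime $k$-tuples.

Our last application concerns subsets of the primes. It needs no hypothesis on their distribution.

\begin{thrm}\label{thrm:Primes}
Let $\epsilon>0$. There are $C,\rho>0$, depending only on $\epsilon$, such that the following holds for all large $x$. Let $(\log x)^C\le z\le x^\rho$, and let $H$ be an integer with $(\log x)^C\le H\le x^{1/3}$. Then for every set $\mathcal P$ of primes,
\[
\sum_{1\le h\le H}\Biggl|\sum_{\substack{p\in\mathcal P\cap[x,2x)\\ p+h\in\mathcal S(z)}}\lambda(p+h)\Biggr|\le\epsilon H\,\frac{V(z)x}{\log x}.
\]
\end{thrm}

If $\mathcal P$ is the set of all primes and $h$ is even, the inner sum has $\gg V(z)x/\log x$ terms, by the Bombieri--Vinogradov theorem and Lemma \ref{lmm:Fundamental}. So for most even $h$ the almost primes $p+h$ produced by the sieve are split nearly evenly between the two parities. For fixed shifts, but without the condition $p+h\in\mathcal S(z)$, see the recent papers \cite{OpenAI,LWW}.

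We use Siegel's theorem, so the size of $x$ required in these results is not effective.

\section{Notation}
The letter $p$ denotes a prime, $e(\alpha)=e^{2\pi i\alpha}$, and $\chi_0$ is the principal character. Terms $o(1)$ tend to zero as $x\to\infty$ with $\epsilon$, $k$ and the constants chosen from them held fixed. They are uniform in all other parameters. Implied constants are absolute unless we indicate otherwise.

We write $\E_n$ for the average over the integers in $[x,2x)$, and $\E_h$ for the average over the integers in $[1,H]$. For a fixed modulus $q$ and a function $F(\chi,t)$, we put
\[
\|F\|_T^2=\sum_{\chi\bmod q}\int_{-T}^T|F(\chi,t)|^2dt .
\]
The \emph{Dirichlet polynomial} of a finitely supported sequence $(a_n)$ means $\sum_na_n\chi(n)n^{-1-it}$.

\section{Outline}\label{sec:Outline}
As in \cite{MR}, the task is to bound the mean square of a Dirichlet polynomial of length $x$ over $|t|\le x/H$. A typical element of $\mathcal S(x^\rho)$ has many prime factors when $\rho$ is small. We use a Tur\'an--Kubilius weight, as in Soundararajan's account \cite{Sound} of \cite{MR}, to replace the polynomial by an average of products
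\[
A\,P_{j_0}P_{j_1}\cdots P_{j_{2k}} .
\]
Here $P_j$ is a normalized sum over primes whose logarithm is proportional to $j$, and the $j_i$ are independent random indices. An upper bound sieve shows that every such product has mean square $O(1)$. This is the trivial bound, but it loses no logarithms, and it remains valid if the total length is slightly reduced. Mean value bounds of this kind appear in \cite{Teravainen,MR2}.

For most $t$ the factor $P_{j_0}$ is very small. If its length were below $H$, we could delete it and apply the trivial bound to what remains. That is the argument of \cite{MR}, and it is not available here, because the remaining product would be too short.

Instead we compare the product with others of nearly the same total length. Fix $t$. If $|P_j|$ typically decays slowly as $j$ grows, we can delete $P_{j_0}$ and cheaply lengthen $P_{j_1}$ to compensate. If not, a telescoping argument with medians shows that we can make the product much larger by lengthening one of $P_{j_1},P_{j_2}$ and shortening the other by slightly more. In both cases, with probability at least $1/5$ the original product is much smaller than another one that obeys the trivial bound. With $k$ independent pairs the probability of failure is at most $(4/5)^k$. The exchange depends on $t$, but this does no harm because we average over the indices. This step, Lemma \ref{lmm:Exchange}, is to our knowledge new.

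The gain comes from repetition. Identities for the primes contain terms with only a few factors, for which we get only a few trials. This is why our argument does not count primes.

\section{Proof of Theorems \ref{thrm:Short}, \ref{thrm:Chowla}, \ref{thrm:Tuples} and \ref{thrm:Primes}}
All four theorems follow from one estimate for character sums.

\begin{prpstn}\label{prpstn:Main}
Let $0<\eta<1/2$. There are constants $2\le C_0\ll\log(1/\eta)$ and $\rho>0$, depending only on $\eta$, such that the following holds for all large $x$. Put $Q=(\log x)^{C_0}$, and let $Q^2\le z\le x^\rho$ and $q\le Q^2$. Then
\[
\sum_{\chi\bmod q}\int_x^{3x}\Biggl|\frac1{qQ}\sum_{y<n\le y+qQ}\lambda_z(n)\chi(n)\Biggr|^2dy\ll\eta x .
\]
\end{prpstn}

We prove this in Sections \ref{sec:Initial}--\ref{sec:Prop}. In the present section we take it as given.

\begin{proof}[Proof of Theorem \ref{thrm:Short}]
Let $\eta$ be a small absolute multiple of $\epsilon$, and take $C=4C_0$. By Dirichlet's theorem there are integers $a$ and $q\le Q^2$ with $|\alpha-a/q|\le1/(qQ^2)$. Cut $(y,y+H]$ into $B=\lfloor H/(qQ)\rfloor$ consecutive intervals $I_b$ of length $qQ$ and a remainder of length at most $Q^3\le H/Q$. On each $I_b$ the function $e((\alpha-a/q)n)$ varies by $O(1/Q)$. Since $\lambda_z\ll\log x$, we get
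\[
\Bigl|\frac1H\sum_{y<n\le y+H}\lambda_z(n)e(\alpha n)\Bigr|\le\frac1B\sum_{b}\Bigl|\frac1{qQ}\sum_{n\in I_b}\lambda_z(n)e\Bigl(\frac{an}q\Bigr)\Bigr|+O\Bigl(\frac{\log x}Q\Bigr).
\]
As $q\le z$, the function $\lambda_z$ is supported on integers coprime to $q$. The Cauchy--Schwarz inequality and orthogonality give
\[
\Bigl|\sum_{n\in I_b}\lambda_z(n)e\Bigl(\frac{an}q\Bigr)\Bigr|^2
\le\phi(q)\sum_{r\bmod q}\Bigl|\sum_{\substack{n\in I_b\\ n\equiv r\ (q)}}\lambda_z(n)\Bigr|^2
=\sum_{\chi\bmod q}\Bigl|\sum_{n\in I_b}\lambda_z(n)\chi(n)\Bigr|^2 .
\]
For $y\in[x,2x]$ the left endpoint of each $I_b$ lies in $[x,3x]$. Squaring and integrating, we see from Proposition \ref{prpstn:Main} that the quantity in the theorem is $O(\eta)+o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thrm:Chowla}]
In this proof implied constants may depend on $k$. Write $f=\lambda_z$ and $\nu=\nu_z$. All our functions are $O(\log x)$. So shifting $n$ by $O(H)$ changes each average below by $O(x^{-1/3})$, and if $C\ge4k+1$ then tuples of shifts with two equal entries contribute $o(1)$.

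We first show that $\E_h|c(h)|$ can be made arbitrarily small, where $c(h)=\E_nf(n)f(n+h)$. Choose $\sigma(h)=\pm1$ with $\sigma(h)c(h)=|c(h)|$ for $1\le h\le H$, and put $\sigma(h)=0$ for other $h$. With $F(n)=\E_h\sigma(h)f(n+h)$ we have
\begin{equation}\label{eq:Dual}
\bigl(\E_h|c(h)|\bigr)^2=\bigl(\E_nf(n)F(n)\bigr)^2\ll\E_n\nu(n)F(n)^2 .
\end{equation}
By Parseval's identity, for every $y$,
\[
\sum_{y<n\le y+H}F(n)^2\le\frac1{H^2}\int_0^1\Bigl|\sum_h\sigma(h)e(-\alpha h)\Bigr|^2\Bigl|\sum_{y<n\le y+2H}f(n)e(\alpha n)\Bigr|^2d\alpha .
\]
Average over $y\in[x,2x]$ and apply Theorem \ref{thrm:Short}, with $2H$ in place of $H$ and a parameter $\epsilon_0$ in place of $\epsilon$. This gives
\begin{equation}\label{eq:FSmall}
\E_nF(n)^2\le4\epsilon_0+o(1).
\end{equation}

We remove the weight $\nu$ from \eqref{eq:Dual} by a case of the densification argument of Conlon, Fox and Zhao \cite{CFZ}. Let $w\ge10$ be a constant and put $\xi=\nu-\nu_w$. Since $\nu_w\ll\log w$, \eqref{eq:FSmall} shows that $\E_n\nu_wF^2\ll\epsilon_0\log w+o(1)$. A change of variables gives
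\[
\E_n\xi(n)F(n)^2=\frac1H\sum_{|l|<H}\E_nf(n)f(n+l)\,\E_h\sigma(h)\sigma(h+l)\xi(n-h)+o(1).
\]
Apply the Cauchy--Schwarz inequality with the weight $\nu(n)\nu(n+l)$, whose average is $O(1)$ by \eqref{eq:Upper}. We obtain
\begin{equation}\label{eq:FourPoint}
(\E_n\xi F^2)^2\ll\frac1H\sum_{|l|<H}\E_h\E_{h'}\bigl|\E_n\nu(n)\nu(n+l)\xi(n-h)\xi(n-h')\bigr|+o(1).
\end{equation}

Suppose that $\bb=(0,l,-h,-h')$ has distinct entries. Expanding $\xi=\nu-\nu_w$ splits the inner average into four terms, two of each sign. By \eqref{eq:Sieve}, each of them equals
\[
\bigl(1+O(e^{-1/(4\rho)})\bigr)\prod_{p\le w}\beta_p(\bb)\prod_{w<p\le z}\beta_p(\bb')+o(1),
\]
where $\bb'$ consists of the entries that carry the weight $\nu$. The first product is the same in all four terms, and is $O((\log w)^4)$. The second is $e^{O(\tau)}$, where
\[
\tau=\frac1w+\sum_{p\mid\Delta,\ p>w}\frac1p .
\]
So the inner average in \eqref{eq:FourPoint} is $\ll(\log w)^4(\tau+e^{-1/(4\rho)})e^{O(\tau)}+o(1)$. A prime $p$ divides $\Delta$ for a proportion $O(1/p)$ of these tuples, so $\tau$ has mean $O(1/w)$. Also $e^\tau\ll\Delta/\phi(\Delta)$, so each fixed power of $e^\tau$ has bounded mean. By the Cauchy--Schwarz inequality, $\tau e^{O(\tau)}$ has mean $O(w^{-1/2})$. Altogether
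\[
\bigl(\E_h|c(h)|\bigr)^2\ll\epsilon_0\log w+(\log w)^2\bigl(w^{-1/4}+e^{-1/(8\rho)}\bigr)+o(1).
\]
This is as small as we wish if we take $w$ large, then $\epsilon_0$ small, and then $\rho$ small.

For general $k$ we follow \cite{MRT}. Put $g_1=f$ and
\[
K_i(n,n')=\E_h\,g_i(n+h)\overline{g_i(n'+h)} .
\]
Expanding the square and using H\"older's inequality, we get
\begin{align*}
\E_{h_1}\cdots\E_{h_k}\Bigl|\E_n\prod_{i=1}^kg_i(n+h_i)\Bigr|^2&=\E_n\E_{n'}\prod_{i=1}^kK_i\\
&\le\bigl(\E_n\E_{n'}K_1^2\bigr)^{1/2}\prod_{i=2}^k\bigl(\E_n\E_{n'}|K_i|^{r}\bigr)^{1/r},
\end{align*}
where $r=2k-2$. For $i\ge2$, \eqref{eq:Upper} gives
\[
\E_n\E_{n'}|K_i|^r\le\E_{h_1}\cdots\E_{h_r}\Bigl(\E_n\prod_{j=1}^r\nu_{z_i}(n+h_j)\Bigr)^2\ll1 .
\]
Finally, $c(h)\ll(h/\phi(h))^2$ by \eqref{eq:Upper}, and so
\[
\E_n\E_{n'}K_1^2\ll\E_hc(h)^2+o(1)\le\bigl(\E_h|c(h)|\bigr)^{1/2}\bigl(\E_h|c(h)|^3\bigr)^{1/2}+o(1),
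\]
where the last mean is $O(1)$. The theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thrm:Tuples}]
The number in question is
\[
2^{-k}V(z)^k\sum_{x\le n<2x}\prod_{i=1}^k\bigl(\nu_z(n+h_i)+\sigma_i\lambda_z(n+h_i)\bigr).
\]
Expand the product. We have $\prod_{p>z}\beta_p(\bh)=1+O_k((\log x)/z)$. Hence by \eqref{eq:Sieve} the term with no factor $\lambda_z$ contributes
\[
\bigl(1+O_k(e^{-1/(4\rho)})+o(1)\bigr)\mathfrak S(\bh)x
\]
to the sum over $n$. Here $\mathfrak S(\bh)\gg_k1$ for admissible $\bh$. Apply Theorem \ref{thrm:Chowla}, with $\delta^2$ in place of $\epsilon$, to each of the other $2^k-1$ terms. Outside a set of at most $2^k\delta H^k$ tuples, all of them are at most $\delta x$ in absolute value. There are $\gg_kH^k$ admissible tuples, since any tuple of distinct multiples of $k!$ is admissible. It remains to take $\delta$ and $\rho$ small in terms of $k$ and $\epsilon$.
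\end{proof}

\begin{proof}[Proof of Theorem \ref{thrm:Primes}]
Apply Theorem \ref{thrm:Chowla} with $k=2$, with $2H$ in place of $H$, and with $g_2=\mathbf 1_{\mathcal P}\,\nu_{x^{1/4}}$. On integers $n\ge x$ the function $g_2$ is $\mathbf 1_{\mathcal P}$ times a constant of order $\log x$. Each $h\in[1,H]$ equals $h_1-h_2$ for at least $H$ pairs $(h_1,h_2)$, and shifting $n$ by $h_2$ changes the inner average by $o(1)$. The result follows after replacing $\epsilon$ by a small absolute multiple of itself.
\end{proof}

\section{Initial considerations}\label{sec:Initial}
We now turn to Proposition \ref{prpstn:Main}. From here on $k$ no longer denotes the size of a tuple. Let $k$ be the least integer with $(4/5)^k\le\eta$, and put $K=2k+1$. Choose positive integers $U$ and $L$, depending only on $\eta$, such that
\[
\log U\ge10K/\eta,\qquad R:=e^{L/(20K)}\ge k/\eta .
\]
We take
\[
C_0=2K+3,\qquad\rho=\frac1{10K(4U)^K},\qquad T_0=\frac x{qQ},\qquad T=\frac{T_0}\eta .
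\]
Note that $e^{-1/(4\rho)}\le\eta$. We write $f=\lambda_z$ and $\nu=\nu_z$.

For a large integer $j$ let $\mathcal P_j$ be the set of primes in $(e^{j/K},e^{(j+1)/K}]$, and define
\[
w_j=\sum_{p\in\mathcal P_j}\frac1p,\qquad P_j(\chi,t)=\frac1{w_j}\sum_{p\in\mathcal P_j}\frac{\chi(p)}{p^{1+it}} .
\]
Then $|P_j|\le1$, and $jw_j\to1$ as $j\to\infty$ by the prime number theorem.

Let $J_0=\lceil K\rho\log x\rceil$ and $J_i=(4U)^iJ_0$. We call an index $j$ \emph{allowed} if $J_0\le j\le J_K/2$. Primes with an allowed index exceed $x^\rho$, and hence exceed $z$. For large $x$ we have $e^{J_K/2+1}\le x^{1/10}$, so each of these primes is at most $x^{1/(10K)}$.

For $0\le i\le2k$ let $\mathcal J_i$ be the set of integers in $[J_i,UJ_i)$. These sets are disjoint. Put
\[
\mu_i=\sum_{j\in\mathcal J_i}w_j=\log U+o(1),\qquad \pi_i(j)=\frac{w_j}{\mu_i}\mathbf 1_{\mathcal J_i}(j).
\]
Let $\bj=(j_0,\dots,j_{2k})$ be a random vector with independent coordinates, where $j_i$ has distribution $\pi_i$. We write $|\bj|=j_0+\dots+j_{2k}$. Since $1/j$ is decreasing, for $0\le d\le J_i/2$ we have
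\begin{equation}\label{eq:Invariance}
\sum_j|\pi_i(j+d)-\pi_i(j)|\le\frac{2\log(3/2)}{\log U}+o(1)\le\frac15 .
\end{equation}

Our weight is
\[
W(n)=\prod_{i=0}^{2k}\Bigl(\frac1{\mu_i}\sum_{j\in\mathcal J_i}\sum_{p\in\mathcal P_j}\mathbf 1_{p\mid n}\Bigr).
\]
We use a bar for the mean value of a periodic function. The $K$ factors of $W$ are independent, and the $i$th has mean $1$ and variance at most $1/\mu_i$. Therefore
\begin{equation}\label{eq:Variance}
\overline{(W-1)^2}\le\prod_{i=0}^{2k}\Bigl(1+\frac1{\mu_i}\Bigr)-1\le\eta .
\end{equation}

For an integer $s$ define
\[
A_s(\chi,t)=\sum_{M_s/e\le m\le4M_s}\frac{f(m)\chi(m)}{m^{1+it}},\qquad M_s=xe^{-s/K},
\]
and let $E(\chi,t)$ be the Dirichlet polynomial of $f(1-W)\mathbf 1_{[x,4x]}$. Suppose that $n=mp_0\cdots p_{2k}\in[x,4x]$ with $p_i\in\mathcal P_{j_i}$. Then $m$ lies in the range of summation of $A_{|\bj|}$. Also $f(n)=-f(m)$, because $K$ is odd and each $p_i$ exceeds $z$. It follows that
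\begin{equation}\label{eq:Decomposition}
F=E-\E_\bj\,A_{|\bj|}P_{j_0}P_{j_1}\cdots P_{j_{2k}}
\end{equation}
is the Dirichlet polynomial of a sequence that agrees with $f$ on $[x,4x]$.

\section{Preparatory lemmas}
The first two lemmas are standard. The first uses the averaging device of Saffari and Vaughan \cite{SV}.

\begin{lmm}\label{lmm:Parseval}
Let $(a_n)$ be finitely supported and let $0<h\le x$. Then
\[
\int_x^{3x}\Bigl|\frac1h\sum_{y<n\le y+h}a_n\Bigr|^2dy\ll x\int_{-\infty}^\infty\Bigl|\sum_n\frac{a_n}{n^{1+it}}\Bigr|^2\min\Bigl(1,\frac x{h|t|}\Bigr)^2dt .
\]
\end{lmm}
\begin{proof}
Let $S(y)=\sum_{n\le y}a_n$. Write $S(y+h)-S(y)$ as the difference of $S(y+v)-S(y)$ and $S(y+v)-S(y+h)$, and average over $v\in[h,2h]$. A change of variables gives
\[
\int_x^{3x}|S(y+h)-S(y)|^2dy\ll\frac xh\int_0^{2h/x}\int_x^{4x}|S(y+uy)-S(y)|^2dy\,du .
\]
By Plancherel's theorem for the Mellin transform,
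\[
\int_0^\infty|S(y+uy)-S(y)|^2\frac{dy}{y^3}=\frac1{2\pi}\int_{-\infty}^\infty\Bigl|\sum_n\frac{a_n}{n^{1+it}}\Bigr|^2\,\Bigl|\frac{(1+u)^{1+it}-1}{1+it}\Bigr|^2dt .
\]
The last quotient is $O(\min(h/x,1/|t|))$ for $0\le u\le2h/x$.
\end{proof}

\begin{lmm}\label{lmm:MeanValue}
Let $(a_n)$ be supported on $[X/3,12X]$, with Dirichlet polynomial $B$. For $T'>0$ we have
\[
\|B\|_{T'}^2\ll\frac{\phi(q)T'}{X^2}\sum_{\substack{|h|\le12X/T'\\ q\mid h}}\sum_n|a_na_{n+h}| .
\]
\end{lmm}
\begin{proof}
The function $(\sin(t/2T')/(t/2T'))^2$ is non-negative, and is $\gg1$ on $[-T',T']$. Its integral against $(n/m)^{it}$ is $2\pi T'\max(0,1-T'|\log(n/m)|)$. Insert this weight, expand the square, and sum over $\chi$. Only pairs with $n\equiv m\pmod q$ and $|\log(n/m)|\le1/T'$ remain, and for these $|n-m|\le12X/T'$.
\end{proof}

\begin{lmm}\label{lmm:Pairs}
Let $G(n)=\sum_ic_i\mathbf 1_{n\equiv r_i\,(m_i)}$ be non-negative, where every $m_i$ lies in $\mathcal S(z)$ and $\sum_i|c_i|\le x^{1/2}$. For $h\ge1$ and $Y\ge1$ we have
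\[
\sum_{n\le Y}\nu(n)\nu(n+h)G(n)\ll\frac h{\phi(h)}Y\,\overline G+x^{4/5}.
\]
\end{lmm}
\begin{proof}
The sum vanishes for odd $h$, so let $h$ be even. Let $\omega(d)$ be the number of roots of $n(n+h)$ modulo $d$. As $G\ge0$, we may replace $\nu(n)\nu(n+h)$ by $V(z)^{-2}\sum_{d\mid n(n+h)}\theta_d^+$. Each $d$ that occurs is coprime to each $m_i$, so the resulting sum is
\[
\frac{Y\,\overline G}{V(z)^2}\sum_d\theta_d^+\frac{\omega(d)}d+O\Bigl((\log x)^2x^{1/2}\sum_{d\le x^{1/4}}|\theta_d^+|\,\omega(d)\Bigr).
\]
The error is $O(x^{4/5})$. By Lemma \ref{lmm:Fundamental}, the first sum over $d$ is $O(V(z)^2h/\phi(h))$.
\end{proof}

The next lemma is the trivial bound mentioned in the outline. It is important that its implied constants do not depend on $\eta$.

\begin{lmm}\label{lmm:Trivial}
Let $T'\ge T_0$.
\begin{enumerate}
\item[(i)] We have $\|E\|_{T'}^2\ll\eta+o(1)T'/T_0$.
\item[(ii)] Let $l_1,\dots,l_r$ be allowed indices, where $r\le K$, and let $s$ satisfy $|l_1+\dots+l_r-s|\le L$. Then
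\[
\|A_sP_{l_1}\cdots P_{l_r}\|_{T'}^2\ll1+o(1)T'/T_0 .
\]
\end{enumerate}
\end{lmm}
\begin{proof}
Let $a_n$ be the coefficients of the polynomial in question. They are supported on $[X/3,12X]$, where $X=x$ in (i) and $X=xe^{(l_1+\dots+l_r-s)/K}\asymp_\eta x$ in (ii). An integer $n\le12X$ has $O_\eta(1)$ prime factors above $x^\rho$, and $1/w_l\ll_\eta\log x$ for allowed $l$. So in both cases $a_n\ll_\eta(\log x)^{K+1}$. The term $h=0$ in Lemma \ref{lmm:MeanValue} therefore contributes
\[
\ll_\eta\frac{qT'}x(\log x)^{2K+2}=\frac{T'}{T_0\log x}.
\]

By symmetry it remains to treat $1\le h\le12X/T'$. For these $h$ we have $h<x^\rho$. In case (i),
\[
|a_na_{n+h}|\le\nu(n)\nu(n+h)G(n),\qquad G(n)=(W(n)-1)^2+(W(n+h)-1)^2,
\]
and $\overline G\le2\eta$ by \eqref{eq:Variance}. In case (ii) the same inequality holds with $G(n)=G_0(n)G_0(n+h)$, where
\[
G_0(n)=\frac1{w_{l_1}\cdots w_{l_r}}\sum_{p_1\in\mathcal P_{l_1},\dots,p_r\in\mathcal P_{l_r}}\mathbf 1_{p_1\cdots p_r\mid n}.
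\]
We have $\overline{G_0}=1$. No prime above $x^\rho$ divides both $n$ and $n+h$, so only coprime pairs of products contribute to $G$. Hence $\overline G\le1$.

There are at most $x^{1/10}$ tuples of primes in $W$ or in $G_0$, so Lemma \ref{lmm:Pairs} applies in both cases. Moreover
\[
\sum_{\substack{1\le h\le Y\\ q\mid h}}\frac h{\phi(h)}\le\frac q{\phi(q)}\sum_{l\le Y/q}\frac l{\phi(l)}\ll\frac Y{\phi(q)} .
\]
Thus the terms $h\ne0$ in Lemma \ref{lmm:MeanValue} contribute $O(\eta)$ in case (i) and $O(1)$ in case (ii).
\end{proof}

We now give the exchange argument. It is a statement about an arbitrary positive sequence.

\begin{lmm}\label{lmm:Exchange}
Let $L,N$ be positive integers and let $R>1$. Let $u_1,u_2$ be independent random integers whose distributions $\pi$ each satisfy
\[
\sum_j|\pi(j+d)-\pi(j)|\le\frac15\qquad(0\le d\le NL).
\]
For any function $g:\mathbb Z\to(0,\infty)$, at least one of the following holds.
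\begin{enumerate}
\item[(a)] There are integers $d_1,d_2\in[-NL,NL]$ with $d_1+d_2=-L$ such that
\[
\Prob\bigl(g(u_1+d_1)g(u_2+d_2)\ge R\,g(u_1)g(u_2)\bigr)\ge\frac15 .
\]
\item[(b)] We have $\Prob\bigl(g(u_1+NL)\ge R^{-N}g(u_1)\bigr)\ge\frac12$.
\end{enumerate}
\end{lmm}
\begin{proof}
For $0\le r\le N$ let $m_i(r)$ be a median of $g(u_i+rL)/g(u_i)$. Thus $m_1(0)=m_2(0)=1$.

Suppose that $m_2(r+1)\le m_1(r)/R$ for some $r<N$, and put $d=(r+1)L$. With probability at least $1/2$ we have
\[
g(u_1+rL)\ge m_1(r)g(u_1).
\]
The set $\mathcal B=\{j:g(j+d)\le m_2(r+1)g(j)\}$ contains $u_2$ with probability at least $1/2$. The distributions of $u_2$ and $u_2-d$ give any set probabilities that differ by at most $1/10$. So with probability at least $2/5$ we have $u_2-d\in\mathcal B$, that is,
\[
g(u_2-d)\ge g(u_2)/m_2(r+1).
\]
These two events are independent, and so (a) holds with $d_1=rL$ and $d_2=-d$. By symmetry, (a) also holds if $m_1(r+1)\le m_2(r)/R$ for some $r<N$.

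In the remaining case $\min_im_i(r+1)\ge R^{-1}\min_im_i(r)$ for all $r<N$. Hence $m_1(N)\ge R^{-N}$, which gives (b).
\end{proof}

Finally we treat the points at which $P_{j_0}$ is not small, in the manner of \cite{MRnote}. We use three classical estimates. If $t_1,\dots,t_Z\in[-2x,2x]$ are $1$-separated and $Y\le x^{2}$, then
\begin{align}
\sum_{i\le Z}\Bigl|\sum_{n\le Y}a_nn^{-it_i}\Bigr|^2&\ll(Y+x)(\log x)\sum_{n\le Y}|a_n|^2,\label{eq:Discrete}\\
\sum_{i\le Z}\Bigl|\sum_{n\le Y}a_nn^{-it_i}\Bigr|^2&\ll(Y+Zx^{1/2})(\log x)\sum_{n\le Y}|a_n|^2.\label{eq:Halasz}
\end{align}
These are the discrete mean value theorem and the Hal\'asz--Montgomery inequality \cite[Theorems 9.4 and 9.6]{IK}. Also, for fixed $B$, and for $q\le(\log x)^B$, $|t|\le x$ and $x^\rho\le Y<Y'\le3Y\le x$, we have
\begin{equation}\label{eq:VK}
\sum_{Y<p\le Y'}\frac{\chi(p)}{p^{1+it}}\ll_{B,\rho}\frac{\mathbf 1_{\chi=\chi_0}}{1+|t|}+(\log x)^{-B}.
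\end{equation}
This is the usual consequence of Siegel's theorem and the Vinogradov--Korobov zero-free region for Dirichlet $L$-functions \cite[Chapter 9]{Montgomery}.

\begin{lmm}\label{lmm:Exceptional}
Let $j_0\in\mathcal J_0$, and let $\mathcal E$ be the set of $(\chi,t)$ with $|t|\le T$ and $|P_{j_0}(\chi,t)|>e^{-j_0/(10K)}$. If $x^{9/10}\le M_s\le x$, then
\[
\|\mathbf 1_{\mathcal E}A_sP_{j_0}\|_T^2\ll\eta .
\]
\end{lmm}
\begin{proof}
Put $M=M_s$ and $T_1=(\log x)^B$, where $B=2C_0+3$.

First consider $\chi=\chi_0$ and $|t|\le T_1$. We use $|P_{j_0}|\le1$, and we may omit $\chi_0$, as it equals $1$ on $\mathcal S(z)$. Write $\nu=\nu^+-\nu^*$, where $\nu^+(m)=V(z)^{-1}\sum_{d\mid m}\theta_d^+$. By the prime number theorem for $\lambda$ and partial summation, $\lambda\nu^+$ contributes to $A_s$ at most
\[
\frac1{V(z)}\sum_{d\le x^{1/4}}\frac1d\Bigl|\sum_{M/(ed)\le m\le4M/d}\frac{\lambda(m)}{m^{1+it}}\Bigr|\ll T_1(\log x)^2e^{-c\sqrt{\log x}}
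\]
for an absolute $c>0$. The integral of the square of this is $o(1)$. The function $\nu^*$ is non-negative, and Lemma \ref{lmm:Fundamental} shows that its sum over any interval of length $Y\ge x^{1/2}$ is $\ll e^{-1/(4\rho)}Y+x^{1/4}\log x\ll\eta Y$. By Lemma \ref{lmm:MeanValue} with modulus $1$, the contribution of $\lambda\nu^*$ to the integral is
\[
\ll\frac{T_1}{M^2}\cdot\eta M\cdot\frac{\eta M}{T_1}=\eta^2 .
\]

At all other points, \eqref{eq:VK} gives $P_{j_0}\ll_\eta(\log x)^{1-B}$. Fix $\chi$, and put $Y=e^{j_0/K}\in[x^\rho,x^{1/10}]$. Choose an integer $r\ll_\eta1$ with $x\le Y^r\le x^{11/10}$. We apply \eqref{eq:Discrete} to $P_{j_0}^r$. This shows that a $1$-separated set of $t$ with $(\chi,t)\in\mathcal E$ has $\ll_\eta Y^{r/5}(\log x)^{2r+1}$ elements. So these $t$ lie in at most $x^{1/4}$ intervals $[l,l+1]$ with $l\in\mathbb Z$. In each interval take a point where $|A_s|$ is largest, and apply \eqref{eq:Halasz} to the even and the odd $l$ separately. Since $x^{3/4}\le M$, we obtain
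\[
\int_{\{t:(\chi,t)\in\mathcal E\}}|A_s(\chi,t)|^2dt\ll(\log x)^3 .
\]
There are at most $(\log x)^{2C_0}$ characters, so these points contribute $\ll_\eta(\log x)^{2C_0+5-2B}=o(1)$ in total.
\end{proof}

\section{Proof of Proposition \ref{prpstn:Main}}\label{sec:Prop}
Apply Lemma \ref{lmm:Parseval} with $h=qQ$ to the coefficients of the polynomial $F$ in \eqref{eq:Decomposition}, for each $\chi$. The left side of the proposition is
\[
\ll x\|F\|_T^2+x\sum_{i\ge0}\Bigl(\frac{T_0}{2^iT}\Bigr)^2\|F\|_{2^{i+1}T}^2 .
\]
Lemma \ref{lmm:Trivial} and Minkowski's inequality give $\|F\|_{T'}^2\ll T'/T_0$ for $T'\ge T_0$. So the sum over $i$ is $O(T_0/T)=O(\eta)$. Also $\|E\|_T^2\ll\eta$ by Lemma \ref{lmm:Trivial}(i), because $T/T_0$ is fixed.

Fix $j_0\in\mathcal J_0$. From now on $\E$ denotes the expectation over $j_1,\dots,j_{2k}$. Put
\[
Z=Z(\bj;\chi,t)=|A_{|\bj|}P_{j_0}P_{j_1}\cdots P_{j_{2k}}| .
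\]
By Minkowski's inequality it suffices to prove that
\begin{equation}\label{eq:Goal}
\|\E Z\|_T\ll\eta^{1/2}.
\end{equation}
We have $Z\le|A_{|\bj|}P_{j_0}|$ and $x^{9/10}\le M_{|\bj|}\le x$. So Lemma \ref{lmm:Exceptional} gives $\|\mathbf 1_{\mathcal E}\E Z\|_T\ll\eta^{1/2}$.

Now fix a point $(\chi,t)\notin\mathcal E$ with $|t|\le T$. Each $P_j$ with $j$ allowed is a non-zero analytic function of $t$. After discarding finitely many points, we may therefore assume that $g(j)=|P_j(\chi,t)|$ is positive for all allowed $j$. We put $g(j)=1$ for other $j$. Let $N=\lceil j_0/L\rceil$. For large $x$,
\[
j_0\le NL\le j_0+L\le2UJ_0=J_1/2 .
\]
By \eqref{eq:Invariance}, Lemma \ref{lmm:Exchange} applies to each of the pairs $(j_{2r-1},j_{2r})$, $1\le r\le k$. Let $\mathcal G_r$ be the event that it provides for the $r$th pair. These events are independent, and each has probability at least $1/5$. Using the Cauchy--Schwarz inequality on the event that none of them occurs, we get
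\begin{equation}\label{eq:Split}
\E Z\le(4/5)^{k/2}(\E Z^2)^{1/2}+\sum_{r=1}^k\E\,Z\mathbf 1_{\mathcal G_r}.
\end{equation}
We bound each term of the last sum by a quantity whose definition does not involve the choices made in Lemma \ref{lmm:Exchange}.

Suppose first that (a) holds for the $r$th pair. Let $\bj'$ be obtained from $\bj$ by adding $d_1$ to $j_{2r-1}$ and $d_2$ to $j_{2r}$. Then $|\bj|=|\bj'|+L$, and on $\mathcal G_r$ we have
\[
Z\le R^{-1}|A_{|\bj'|+L}P_{j_0}P_{j_1'}\cdots P_{j_{2k}'}| .
\]
The map $\bj\mapsto\bj'$ is injective, and $j_i/2\le j_i'\le3j_i/2$. Hence $w_{j_i}\le2w_{j_i'}$, and $j_i'$ lies in the set $\mathcal J_i^*$ of integers in $[J_i/2,2UJ_i]$. For $1\le i\le2k$ this set consists of allowed indices. Therefore $\E Z\mathbf 1_{\mathcal G_r}\le4R^{-1}Y_0$, where
\[
Y_0=\sum_{j_1'\in\mathcal J_1^*,\dots,j_{2k}'\in\mathcal J_{2k}^*}\Bigl(\prod_{i=1}^{2k}\frac{w_{j_i'}}{\mu_i}\Bigr)|A_{|\bj'|+L}P_{j_0}P_{j_1'}\cdots P_{j_{2k}'}|
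\]
and $j_0'=j_0$. The weights in this sum total at most $(1+2/\log U)^{2k}\le2$.

Suppose instead that (b) holds for the $r$th pair. Since $(\chi,t)\notin\mathcal E$ and $j_0\ge2L$,
\[
|P_{j_0}|R^N\le\exp\Bigl(-\frac{j_0}{10K}+\frac{j_0+L}{20K}\Bigr)\le R^{-1}.
\]
So on $\mathcal G_r$ we have $|P_{j_0}P_{j_{2r-1}}|\le R^{-1}|P_{j_{2r-1}+NL}|$. Therefore $\E Z\mathbf 1_{\mathcal G_r}\le R^{-1}Y_r$, where
\[
Y_r=\E\,\Bigl|A_{|\bj|}P_{j_{2r-1}+NL}\prod_{\substack{1\le i\le2k\\ i\ne2r-1}}P_{j_i}\Bigr| .
\]
The indices of the prime sums in $Y_r$ are allowed, and their sum is $|\bj|-j_0+NL$, which is within $L$ of $|\bj|$.

Inserting these bounds into \eqref{eq:Split}, we find that for almost every $(\chi,t)\notin\mathcal E$ with $|t|\le T$,
\[
\E Z\le\eta^{1/2}(\E Z^2)^{1/2}+\frac{4k}RY_0+\frac1R\sum_{r=1}^kY_r .
\]
Lemma \ref{lmm:Trivial}(ii) applies to every product that occurs in $Z$, $Y_0$ or $Y_r$. It gives $\E\|Z\|_T^2\ll1$ and, with Minkowski's inequality, $\|Y_r\|_T\ll1$ for $0\le r\le k$. Hence
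\[
\|(1-\mathbf 1_{\mathcal E})\E Z\|_T\ll\eta^{1/2}+\frac kR\ll\eta^{1/2}.
\]
This proves \eqref{eq:Goal}, and with it Proposition \ref{prpstn:Main}.\qed

\begin{thebibliography}{99}
\bibitem{CFZ} D. Conlon, J. Fox and Y. Zhao, \emph{A relative Szemer\'edi theorem}, Geom. Funct. Anal. 25 (2015), 733--762.
\bibitem{Friedlander} J. B. Friedlander, \emph{Sifting short intervals}, Math. Proc. Cambridge Philos. Soc. 91 (1982), 9--15.
\bibitem{GM} L. Guth and J. Maynard, \emph{New large value estimates for Dirichlet polynomials}, arXiv:2405.20552.
\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc. Colloq. Publ. 53, 2004.
\bibitem{LT} J. D. Lichtman and J. Ter\"av\"ainen, \emph{On the Hardy--Littlewood--Chowla conjecture on average}, Forum Math. Sigma 10 (2022), e57.
\bibitem{LWW} G. L\"u, Z. Wang and J. Wu, \emph{On the Hardy--Littlewood--Chowla conjecture}, arXiv:2610.20242.
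\bibitem{Matomaki} K. Matom\"aki, \emph{Almost primes in almost all very short intervals}, J. London Math. Soc. 106 (2022), 1061--1097.
\bibitem{MRnote} K. Matom\"aki and M. Radziwi\l\l, \emph{A note on the Liouville function in short intervals}, arXiv:1502.02374.
\bibitem{MR} K. Matom\"aki and M. Radziwi\l\l, \emph{Multiplicative functions in short intervals}, Ann. of Math. 183 (2016), 1015--1056.
\bibitem{MR2} K. Matom\"aki and M. Radziwi\l\l, \emph{Multiplicative functions in short intervals II}, arXiv:2007.04290.
\bibitem{MRT} K. Matom\"aki, M. Radziwi\l\l\ and T. Tao, \emph{An averaged form of Chowla's conjecture}, Algebra Number Theory 9 (2015), 2167--2196.
\bibitem{MT} K. Matom\"aki and J. Ter\"av\"ainen, \emph{Almost primes in almost all short intervals II}, Trans. Amer. Math. Soc. 376 (2023), 5433--5459.
\bibitem{Dense} J. Maynard, \emph{Dense clusters of primes in subsets}, Compos. Math. 152 (2016), 1517--1554.
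\bibitem{Menon} S. Menon, \emph{Improved bounds for multiplicative functions in almost all short intervals}, arXiv:2607.15574.
\bibitem{Montgomery} H. L. Montgomery, \emph{Ten Lectures on the Interface between Analytic Number Theory and Harmonic Analysis}, CBMS Regional Conf. Ser. in Math. 84, 1994.
\bibitem{OpenAI} OpenAI, \emph{Prime predecessors with an even number of prime factors}, preprint (2026), \url{https://github.com/openai/math}.
\bibitem{Polymath} D. H. J. Polymath, \emph{Variants of the Selberg sieve, and bounded intervals containing many primes}, Res. Math. Sci. 1 (2014), Art. 12.
\bibitem{SV} B. Saffari and R. C. Vaughan, \emph{On the fractional parts of $x/n$ and related sequences II}, Ann. Inst. Fourier 27 (1977), no. 2, 1--30.
\bibitem{Selberg} A. Selberg, \emph{On the normal density of primes in small intervals, and the difference between consecutive primes}, Arch. Math. Naturvid. 47 (1943), 87--105.
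\bibitem{Sound} K. Soundararajan, \emph{The Liouville function in short intervals [after Matom\"aki and Radziwi\l\l]}, arXiv:1606.08021.
\bibitem{Teravainen} J. Ter\"av\"ainen, \emph{Almost primes in almost all short intervals}, Math. Proc. Cambridge Philos. Soc. 161 (2016), 247--281.
\end{thebibliography}
\end{document}
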